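\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Lp}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Si}{\mathcal{S}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\Id}{\mathbf{1}}
\newcommand{\nv}{\mathbf{n}}
\newcommand{\pd}{\partial}
\newcommand{\vf}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Lattices of billiards and piecewise hyperbolic maps]{Space-time chaos in lattices of coupled Sinai billiards and piecewise hyperbolic maps}
\author{Claude}
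\date{Autonomous unpublished manuscript}

\begin{abstract}
We place a finite horizon Sinai billiard at each site of $\Z^d$ and couple the collision maps by a weak interaction of finite range. We prove that the resulting infinite-dimensional system has a unique SRB measure. This measure attracts Lebesgue measure exponentially fast, mixes exponentially in space and time, satisfies the Central Limit Theorem and depends H\"older continuously on the interaction. For finite lattices, neither the admissible coupling strength nor the rates depend on the number of sites. The same holds for a class of piecewise hyperbolic surface maps.
\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

The direct study of transfer operators for hyperbolic maps with discontinuities was taken up by Demers and Liverani \cite{DL1}. For surface maps, they obtained both the statistical properties and the stability of these properties under perturbation. Their program has since reached higher dimensional maps \cite{BG}, dispersing billiards and their perturbations \cite{DZ1,DZ2}, and billiard flows \cite{BDL}. See \cite{DL2} for a recent survey and \cite{Y,CM,BT} for the parallel geometric theory.

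All these results concern a fixed number of degrees of freedom, whereas statistical mechanics calls for estimates that survive when this number tends to infinity. The existing stability theorems do not provide them. If $N$ systems interact with their neighbors with strength $\ve$, then the total perturbation is of order $\ve N$, and the number of branches of the map that meet at a point is exponential in $N$.

The problem of space-time chaos in lattices of interacting maps was posed by Bunimovich and Sinai \cite{BS}. It has been solved in two situations. For smooth expanding or hyperbolic local maps, structural stability provides a symbolic coding to which one can apply cluster expansions \cite{BS,PS,BK,JP}. For piecewise expanding interval maps there is no such coding, but one can work with measures of bounded variation. There, existence of an SRB measure goes back to \cite{KK}, while uniqueness and exponential mixing were proved by Keller and Liverani \cite{KL1}; see also \cite{BGK,KL2}.

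Systems with hard collisions belong to neither class. They are not structurally stable, and they have contracting directions which destroy bounded variation. For interacting billiard particles there are ergodicity results with finitely many particles \cite{BLPS} and mean-field limits \cite{Ca}, and anisotropic spaces have been used for smooth Anosov maps with mean-field coupling \cite{BLS}. To our knowledge, however, neither uniqueness of the SRB measure nor a rate of mixing uniform in the volume has been obtained for a lattice of non-Markov hyperbolic maps with singularities.

Here we prove both, for a class of local dynamics which contains every finite horizon Sinai billiard (Theorem~\ref{thm:billiards}). The interaction may be conservative or dissipative.

The paper is organized as follows. Section~\ref{setting} contains the definitions and results. In Section~\ref{leaves} we study unstable leaves of the lattice. We write each branch of the local map in the implicit, or cross, form familiar from homoclinic bifurcation theory \cite{PY}. In this form a billiard is smooth up to and including tangential collisions.

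In Section~\ref{inequalities} we prove a Lasota-Yorke inequality, uniform in the volume, for families of densities on leaves. These families are a many-dimensional version of the standard families of \cite{CD,CM}. The unbounded derivative is handled without homogeneity strips, in the spirit of \cite{R,L}.

Section~\ref{decay} is the core of the argument. From \cite{KL1} we take two ideas: measuring the influence of one site at a time, and decoupling that site for a while. In the expanding case the resulting error has small total variation. This fails here, because the two measures being compared live on different leaves. We therefore introduce a second seminorm, which measures the effect of displacing a leaf at a single site, and we close a system of inequalities for the two seminorms. The second seminorm plays the role that the comparison of nearby leaves has in \cite{DL1}.

The statistical properties and their stability are deduced in Section~\ref{statistics}. Section~\ref{applications} treats billiards and piecewise hyperbolic maps.

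\begin{rem}
As usual for coupled map lattices, time is discrete: each particle makes one collision and then the interaction acts. We do not treat coupled flows or exchange of energy. Beyond elementary geometry, the only fact about billiards that we quote is the equidistribution, without any rate, of the images of an unstable curve under a single uncoupled map.
\end{rem}

\begin{convention}
The letter $C$ stands for constants that depend only on the local dynamics and on the dimension and range of the interaction. Further dependencies are shown by subscripts. No constant depends on the set of sites $\Lambda$ or on the coupling strength $\ve$. We always assume that $\ve$ is small enough in terms of such constants.
\end{convention}

\section{Setting, Definitions and Results}
\label{setting}

\subsection{The Local Dynamics}
\label{local}

Let $I=[-1,1]$ and $B=I^2$. We write points of $\R^2$ as $x=(u,s)$ and use the maximum norm. A \emph{wall} is a curve $\{u=\ell(s)\}$, where $\ell:\R\to\R$ is $1$-Lipschitz. A \emph{cell} is a set $\{\ell^-(s)<u<\ell^+(s)\}$ defined by two walls.

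Write $(u,s)\preceq(\bar u,\bar s)$ if $|\bar s-s|\le\bar u-u$. A set $D$ is \emph{order convex} if $x\preceq y\preceq z$ and $x,z\in D$ imply $y\in D$. A nonempty, bounded, open, order convex set is a cell: take $\ell^-(s)=\inf(u_0+|s-s_0|)$ and $\ell^+(s)=\sup(u_0-|s-s_0|)$ over $(u_0,s_0)\in D$.

A \emph{local system} is a finite set $E$ of branches. A branch $e$ consists of a cell $D_e$, a $\C^1$ function $\psi_e:B\to[0,1]$ and an $\alpha$-H\"older map $T_e:D_e\cap B\to\frac12B$, where $0<\alpha\le1$. We set $w_e=\psi_e\Id_{D_e}$ and assume the following.

\begin{itemize}
\item[(H1)] There is a finite union of walls $\Si$, including those which define the $D_e$, such that $\sum_ew_e=1$ on $B\setminus\Si$.
\item[(H2)] There are $\gamma<1$ and $\gamma$-Lipschitz $\C^2$ maps $\chi_e=(a_e,b_e):\R^2\to2I\times\frac12I$, with bounded second derivatives, such that
\[
T_e(u,s)=(u',s')\quad\Longrightarrow\quad(u,s')=\chi_e(u',s)\ \text{ and }\ \pd_1a_e(u',s)\ne0 .
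\]
\item[(H3)] There are $\kappa\in(\gamma,1)$ and $\theta_0<1$ such that $\sum_e\lambda_e\psi_e\le\theta_0$ on $B$. Here $\lambda_e$ is the supremum of $|\pd_1a_e|/(1-\kappa|\pd_2a_e|)$ over the points $(u',s)$ that occur in (H2).
\end{itemize}
Define a Markov kernel on $B$ by $Q(x,\cdot)=\sum_ew_e(x)\delta_{T_ex}$ for $x\notin\Si$, and by $Q(x,\cdot)=\delta_0$ for $x\in\Si$.
\begin{itemize}
\item[(H4)] There is a probability measure $\mu_0$ with the following property. If $\nu$ is a probability measure on a $\C^2$ curve $\{s=c(u)\}\subset B$ with $|c'|\le\kappa$, absolutely continuous with respect to length, then $\nu Q^n\to\mu_0$ weakly.
\end{itemize}

When the $D_e$ are disjoint, $Q$ is simply a piecewise smooth map. In our applications the randomness serves only to choose among overlapping charts. Condition (H2) is uniform hyperbolicity, with $u$ the unstable coordinate. The derivative of $T_e$ may be unbounded, since $\pd_1a_e$ may tend to zero at $\pd D_e$. Condition (H3) is a one-step expansion condition, and (H4) is qualitative mixing.

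\subsection{The Lattice and its Transfer Operator}

Fix integers $d,r_0\ge1$ and set $|i|=r_0^{-1}\max_k|i_k|$ for $i\in\Z^d$. Let $\Lambda\subset\Z^d$ be finite or infinite. For $A\subset\Lambda$ put $A^{+r}=\{i\in\Lambda:\dist(i,A)\le r\}$.

A \emph{coupling} is a map $\Phi$ of $(\R^2)^\Lambda$ of the form $\Phi(x)_i=x_i+h_i(x)$. We require that $h_i=(h_i^u,h_i^s)$ be a $\C^2$ function of the variables $x_j$, $|j-i|\le1$, whose partial derivatives of order $0$, $1$ and $2$ are bounded by $\ve$. Translation invariance is not assumed.

One step of the lattice dynamics applies $Q$ independently at all sites and then applies $\Phi$. This defines a Markov chain $(X^n)_{n\ge0}$ on $B^\Lambda$. It acts on functions and on measures by
\[
P\vf=Q^{\otimes\Lambda}(\vf\circ\Phi),\qquad\Lp\nu(\vf)=\nu(P\vf).
\]
We will often use \emph{locality}: if $\vf$ depends only on the sites in $A$, then $P\vf$ depends only on those in $A^{+1}$. Likewise, if $\vf$ does not depend on the sites in $A^{+1}$, then $P\vf$ does not depend on those in $A$.

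\subsection{Definition of the Norms}
\label{norms}

Let $\Lambda$ be finite. For a $\Lambda\times\Lambda$ matrix $G$ depending on $u\in\R^\Lambda$, let $G^\circ$ be its off-diagonal part, and set
\[
|G|_i=\sum_je^{|i-j|}|G_{ij}|,\qquad|\pd G|_i=\sum_{j,k}e^{|i-k|}|\pd_kG_{ij}| .
\]
Put $\zeta=\sqrt\ve$. An \emph{admissible leaf} is a $\C^2$ map $g:\R^\Lambda\to I^\Lambda$, identified with its graph, such that $G=Dg$ satisfies
\begin{equation}
\label{eq:leaf}
|G_{ii}|\le\kappa,\qquad|G^\circ|_i\le\zeta(1-|G_{ii}|),\qquad|\pd G|_i\le H(1-|G_{ii}|)
\end{equation}
everywhere and for all $i$. The constant $H\ge1$ is chosen in Lemma~\ref{lem:invariance}. Note that the conditions for the index $i$ involve only the component $g_i$. We compare leaves by $d_i(g,\bar g)=\sup_{(2I)^\Lambda}|g_i-\bar g_i|$.

A \emph{density} is a function $\rho$ of bounded variation on $\R^\Lambda$, of either sign, which vanishes outside $I^\Lambda$. Let $V_j(\rho)$ be the total variation of the measure $\pd_j\rho$ on $\R^\Lambda$. This is the integral of the variations of $\rho$ along the lines in direction $j$, so that
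\begin{equation}
\label{eq:sup}
|\rho|_1\le2\int\operatorname*{ess\,sup}_{u_j}|\rho|\;du_{\ne j}\le V_j(\rho).
\end{equation}
A \emph{family} $\G=(g_\xi,\rho_\xi)_\xi$ is a measurable collection of admissible leaves and densities, indexed by a measure space. We define
\[
[\G](\vf)=\iint\vf(u,g_\xi(u))\rho_\xi(u)\,du\,d\xi,
\]
\[
|\G|=\int|\rho_\xi|_1\,d\xi,\qquad Z(\G)=\max_{j\in\Lambda}\int V_j(\rho_\xi)\,d\xi .
\]
Thus $[\G]$ is a signed measure on $B^\Lambda$, and $|\G|\le Z(\G)$.

Two families form a \emph{$(q,\eta)$-pair} if they have the same densities, their leaves have the same components at all sites $i\ne q$, and $d_q(g_\xi,\bar g_\xi)\le\eta$ for all $\xi$. The operator
\[
R_q\vf(x)=\frac12\int_I\vf\big(x_{\ne q},(t,0)\big)\,dt
\]
resamples site $q$, and we write $R_A=\prod_{q\in A}R_q$. Let $\beta=\alpha/4$. For a bounded Borel function $\vf$ on $B^\Lambda$, define the \emph{stable} and \emph{unstable seminorms} by
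\begin{align}
\|\vf\|_s&=\sup\big\{\eta^{-\beta}\big|[\G](\vf)-[\bar\G](\vf)\big|:\ (\G,\bar\G)\text{ a $(q,\eta)$-pair},\ Z(\G)\le1\big\},\label{eq:s}\\
\|\vf\|_u&=\sup\big\{\big|[\G](\vf-R_q\vf)\big|:\ Z(\G)\le1\big\}.\label{eq:u}
\end{align}
The suprema run also over $q\in\Lambda$ and $\eta>0$. Set $\|\vf\|_*=|\vf|_\infty+\|\vf\|_s$.

\subsection{Statement of Results}
\label{results}

In Section~\ref{families} we define a family $\Lp\G$ such that $[\Lp\G]=\Lp[\G]$ and $|\Lp\G|=|\G|$. Everything rests on the following two estimates.

\begin{proposition}
\label{prop:main}
There are $\theta,\sigma\in(0,1)$ such that, for $\ve$ small, every finite $\Lambda$, every coupling and all $n\ge0$,
\begin{align}
Z(\Lp^n\G)&\le\theta^nZ(\G)+C|\G|,\label{eq:ly}\\
\|P^n\vf\|_s+\|P^n\vf\|_u&\le C\sigma^n\|\vf\|_* .\label{eq:main}
\end{align}
\end{proposition}

Now let $\Lambda$ be arbitrary. A probability measure on $B^\Lambda$ is \emph{$K$-regular} if each of its finite-dimensional marginals is a weak limit of probability measures $[\G]$ with nonnegative densities and $Z(\G)\le K$. It is \emph{regular} if it is $K$-regular for some $K$. An \emph{SRB measure} is a regular measure fixed by $\Lp$.

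For example, suppose that $\rho$ is a probability density on $B$ with $\int\operatorname{Var}\rho(\cdot,s)\,ds\le K$. Using constant leaves, one sees that the product measure with marginals $\rho$ is $K$-regular. In particular, Lebesgue measure is regular.

An \emph{observable} is a Lipschitz function $f$ of the sites in a nonempty finite set $A_f$. We set $\|f\|=|f|_\infty+\sum_i\operatorname{Lip}_i(f)$, where $\operatorname{Lip}_i$ is the Lipschitz constant in $x_i$.

\begin{theorem}
\label{thm:srb}
Assume (H1)--(H4). There are $\ve>0$ and $\sigma\in(0,1)$ such that, for every $\Lambda\subset\Z^d$ and every coupling, there is a unique SRB measure $\mu$. Moreover, the following hold for all observables $f,f'$ and every $K$-regular measure $\nu$.
\begin{enumerate}
\item $|\Lp^n\nu(f)-\mu(f)|\le CK|A_f|\,\|f\|\,\sigma^n$.
\item $|\mu(f\,P^nf')-\mu(f)\mu(f')|\le C|A_f\cup A_{f'}|\,\|f\|\,\|f'\|\,\sigma^{\,n+\dist(A_f,A_{f'})}$.
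\item Let $X^0$ have law $\nu$ and put $S_n=\sum_{k<n}f(X^k)$. Then $S_n/n\to\mu(f)$ almost surely, and $(S_n-n\mu(f))/\sqrt n$ converges in law to a centered, possibly degenerate, Gaussian.
\end{enumerate}
\end{theorem}

The SRB measure is stable, and its response to a perturbation is local.

\begin{theorem}
\label{thm:stability}
The SRB measures $\mu,\bar\mu$ of two couplings $\Phi,\bar\Phi$ satisfy
\[
|\mu(f)-\bar\mu(f)|\le C\|f\|\sum_{i\in\Lambda}\sigma^{\dist(i,A_f)}\,|h_i-\bar h_i|_\infty^\beta .
\]
\end{theorem}

\subsection{Billiards and Piecewise Hyperbolic Maps}
\label{examples}

Consider finitely many disjoint convex scatterers on the two-torus, with $\C^3$ boundaries of positive curvature. Assume that the horizon is finite, that is, every ray meets the interior of a scatterer. The collision space $\M$ consists of one cylinder $(\R/2\pi\Z)\times[-\frac\pi2,\frac\pi2]$ for each scatterer. Its coordinates are the direction $\vartheta$ of the outer normal and the angle $\phi$ from this normal to the outgoing velocity. Let $T$ be the collision map and $m$ its smooth invariant probability measure.

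A coupling on $\M^\Lambda$ is defined as before, in the coordinates $(\vartheta,\phi)$. We require in addition that the $\phi$-component of $h_i$ vanish when $\phi_i=\pm\frac\pi2$, so that $\Phi$ maps $\M^\Lambda$ into itself. The lattice dynamics is the deterministic map
\[
F(x)=\Phi\big((Tx_i)_{i\in\Lambda}\big).
\]
Regular measures on $\M^\Lambda$ are defined through the charts of Section~\ref{applications}. They include $m^\Lambda$.

\begin{theorem}
\label{thm:billiards}
For every finite horizon Sinai billiard there is $\ve>0$ such that Theorems~\ref{thm:srb} and \ref{thm:stability} hold for $F$, for all $\Lambda\subset\Z^d$, with $P\vf=\vf\circ F$ and $X^n=F^n(X^0)$. In particular, $F^n_*m^\Lambda$ converges exponentially fast to the unique SRB measure $\mu$, and $m^\Lambda$-almost every orbit is equidistributed with respect to $\mu$.
\end{theorem}

A dissipative example is the coupling $\phi_i\mapsto\phi_i+t\cos\phi_i\sum_{j\sim i}\sin(\phi_j-\phi_i)$ with $t$ small. A conservative one is $r_i\mapsto r_i+t\sum_{j\sim i}\sin\phi_j$, where $r$ denotes arclength on the scatterers. In the second case $\mu=m^\Lambda$, and the theorem shows that this measure is exponentially mixing in space and time.

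Next, let $\M$ be a closed surface with normalized area $m$. Suppose that finitely many compact $\C^1$ arcs divide $\M$ into finitely many open pieces, and that on each piece $T$ extends to a $\C^2$ diffeomorphism of a neighborhood of the closure onto its image. Suppose also that there are continuous transverse fields of closed cones $C^u$ and $C^s$ on $\M$. We require that $C^u$ be strictly invariant and expanded under these extensions, and $C^s$ under their inverses. Assume further that:
\begin{itemize}
\item[(P1)] the arcs are nowhere tangent to $C^u$;
\item[(P2)] the largest number $K(n)$ of itineraries of length at most $n$ whose domains have a common point in their closures grows subexponentially;
\item[(P3)] the images of all absolutely continuous probability measures on $\C^2$ curves tangent to $C^u$ converge weakly to one and the same measure.
\end{itemize}
These are maps of the kind studied in \cite{Y,DL1}. As in \cite{Y}, transversality and complexity refer here to the singularities of $T$ and not to those of $T^{-1}$. On $\M^\Lambda$, a coupling is a map of range $r_0$ whose components are $\ve$-close in $\C^2$ to those of the identity.

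\begin{theorem}
\label{thm:maps}
For every sufficiently large $k$, the conclusions of Theorem~\ref{thm:billiards} hold with $T^k$ as the local map.
\end{theorem}

The iterate is needed only to obtain the one-step conditions (H2) and (H3). For billiards no iterate is needed.

\section{Admissible Leaves}
\label{leaves}

Until the end of Section~\ref{decay}, the set $\Lambda$ is finite. Write $\|G\|=\max_i|G|_i$ and $\|\pd G\|=\max_i|\pd G|_i$. The triangle inequality in $\Z^d$ gives
\begin{equation}
\label{eq:algebra}
\begin{gathered}
|GG'|_i\le|G|_i\|G'\|,\qquad|\pd(G\circ U)|_i\le|\pd G|_i\|DU\|,\\
|\pd(GG')|_i\le|\pd G|_i\|G'\|+|G|_i\|\pd G'\| .
\end{gathered}
\end{equation}
For matrices, $\Or(\cdot)$ refers to the norm $\|\cdot\|$. Note that $|G_{ij}|\le e^{-|i-j|}\|G\|$.

\subsection{The Graph Transform}

Let $g$ be admissible and $e=(e_i)\in E^\Lambda$. By (H2) and the contraction principle, for each $v\in\R^\Lambda$ the system $u_i=a_{e_i}(v_i,g_i(u))$ has a unique solution $u=U(v)$. The map $U$ is $\C^2$. Set
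\[
\tilde g_i(v)=b_{e_i}\big(v_i,g_i(U(v))\big),\qquad\Psi(v)=v+h^u(v,\tilde g(v)).
\]
We will see that $D\Psi=1+\Or(\ve)$, so that $\Psi$ is a diffeomorphism of $\R^\Lambda$. Hence $\Phi$ maps the graph of $\tilde g$ onto the graph of a function, which we call $g_e$. Iterating, we obtain $g_\omega$ for every finite word $\omega$ in the alphabet $E^\Lambda$, whether or not an orbit follows this word.

\begin{lemma}
\label{lem:invariance}
The constant $H$ can be chosen so that, for $\ve$ small, $g_e$ is admissible whenever $g$ is.
\end{lemma}

\begin{proof}
In this proof $C$ does not depend on $H$. Let $a_1,a_2,b_1,b_2$ be the diagonal matrices formed by the partial derivatives of $a_{e_i}$ and $b_{e_i}$ at $(v_i,g_i(U(v)))$. With $G=Dg(U(v))$ and $\tilde G=D\tilde g(v)$, we have
\begin{equation}
\label{eq:DU}
DU=(1-a_2G)^{-1}a_1,\qquad\tilde G=b_1+b_2G\,DU .
\end{equation}
Put $L=b_2(1-Ga_2)^{-1}$. Let $U_0,\tilde G_0,L_0$ be the diagonal matrices obtained from $DU,\tilde G,L$ on replacing $G$ by its diagonal part. Then
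\begin{equation}
\label{eq:diag}
DU=U_0+\Or(\zeta),\qquad L=L_0+\Or(\zeta),\qquad\tilde G=\tilde G_0+LG^\circ U_0 .
\end{equation}

Consider the $i$th diagonal entries and let $y=|G_{ii}|$. By (H2), $|a_1|+|a_2|\le\gamma$ and $|b_1|+|b_2|\le\gamma$. Therefore $|U_0|\le\gamma$ and
\[
|\tilde G_0|\le\gamma-|b_2|+|b_2|\frac{y(1-|a_2|)}{1-y|a_2|}=\gamma-\frac{|b_2|(1-y)}{1-y|a_2|}.
\]
It follows that $|\tilde G_0|\le\gamma$ and
\begin{equation}
\label{eq:adapted}
|L_0|(1-y)\le\gamma-|\tilde G_0|\le\gamma(1-|\tilde G_0|).
\end{equation}
From \eqref{eq:leaf}, \eqref{eq:diag} and \eqref{eq:adapted} we get
\[
|\tilde G-\tilde G_0|_i\le\gamma\zeta\big(1-|(\tilde G_0)_{ii}|\big)+C\zeta^2 .
\]
Differentiating \eqref{eq:DU}, we find that $\pd_k\tilde G$ equals $L\,\pd_k(Dg\circ U)\,DU$ plus terms in which the derivative falls on one of $a_1,a_2,b_1,b_2$. By \eqref{eq:algebra}, the latter terms contribute at most $C$ to $|\pd\tilde G|_i$. Since $\|DU\|\le1$, \eqref{eq:adapted} yields
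\[
|\pd\tilde G|_i\le\gamma H\big(1-|(\tilde G_0)_{ii}|\big)+C\zeta H+C .
\]

The Jacobian matrices $J$ of $v\mapsto h^u(v,\tilde g(v))$ and $v\mapsto h^s(v,\tilde g(v))$ satisfy $\|J\|\le C\ve$ and $\|\pd J\|\le C\ve H$. Since $\ve=\zeta^2$, the matrix $G'=Dg_e$ therefore satisfies $|G'_{ii}|\le\gamma+C\zeta$ and
\[
|G'^\circ|_i\le\gamma\zeta(1-|G'_{ii}|)+C\zeta^2,\qquad|\pd G'|_i\le\gamma H(1-|G'_{ii}|)+C\zeta H+C .
\]
Take $H\ge2C(1-\gamma)^{-1}(1-\kappa)^{-1}$. Then \eqref{eq:leaf} holds for $\zeta$ small. Finally, $|g_e|\le\frac12+\ve\le1$.
\end{proof}

Fix $\gamma_1\in(\sqrt\kappa,1)$. A bar indicates objects computed from a second leaf $\bar g$ and a second coupling $\bar\Phi$.

\begin{lemma}
\label{lem:contraction}
Suppose that, for some $q$ and all $i$,
\begin{equation}
\label{eq:close}
d_i(g,\bar g)\le\eta e^{-|i-q|},\qquad|h_i-\bar h_i|_\infty\le\eta'e^{-|i-q|}.
\end{equation}
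Then $d_i(g_\omega,\bar g_\omega)\le C(\gamma_1^n\eta+\eta')e^{-|i-q|}$ for every word $\omega$ of length $n$.
\end{lemma}

\begin{proof}
We may assume $n\ge1$ and $\eta+\eta'>0$. Fix $u$ and let $x^n=(u,g_\omega(u))$. By construction there are points $x^{t}=(u^t,s^t)$ and $y^t=(v^t,z^t)$ such that $s^0=g(u^0)$ and, for $1\le t\le n$,
\[
x^t=\Phi(y^t),\qquad(u_i^{t-1},z_i^t)=\chi_{\omega_{t,i}}(v_i^t,s_i^{t-1}).
\]
Do the same for $\bar x^n=(u,\bar g_\omega(u))$. Let $p_t,r_t,\tilde p_t,\tilde r_t$ be the sizes of $u^t-\bar u^t$, $s^t-\bar s^t$, $v^t-\bar v^t$, $z^t-\bar z^t$ in the norm $\max_ie^{|i-q|}|\cdot_i|$. Then
\[
\max\{p_{t-1},\tilde r_t\}\le\gamma\max\{\tilde p_t,r_{t-1}\},
\]
while $|p_t-\tilde p_t|$ and $|r_t-\tilde r_t|$ are at most $C\ve\max\{\tilde p_t,\tilde r_t\}+\eta'$. For $\ve$ small these imply
\[
\max\{p_{t-1},r_t\}\le\kappa\max\{p_t,r_{t-1}\}+C\eta' .
\]
Moreover $p_n=0$ and, since $u^0\in(2I)^\Lambda$, $r_0\le\eta+(\kappa+\zeta)p_0$. Let $W$ be the maximum over $0\le t\le n$ of $\max\{p_t,r_t\}/(\gamma_1^t\eta+\eta')$. If $\kappa+\zeta\le\gamma_1^2$, the above inequalities give $W\le\gamma_1W+C$. Hence $W\le C$, and the resulting bound on $r_n$ is the claim.
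\end{proof}

\subsection{Operations on Families}
\label{families}

\emph{Evolution.} Given $g$, write $x_i=x_i(u)=(u_i,g_i(u))$ and $w_e(x)=\prod_iw_{e_i}(x_i)$. Let $\Omega_e$ be the open set of those $u\in(-1,1)^\Lambda$ for which $x_i\in D_{e_i}$ for all $i$. For $u\in\Omega_e$, let $Y_e(u)$ be the vector of first coordinates of the points $T_{e_i}x_i$.

By (H2), $U\circ Y_e$ is the identity and $(T_{e_i}x_i)_i$ lies on the graph of $\tilde g$. By (H2) and \eqref{eq:DU}, $DU$ is invertible at $Y_e(u)$. Thus $Y_e$ is a $\C^2$ diffeomorphism onto its image. For a density $\rho$, let $\rho_e$ be the density of the image of $\rho\,w_e\,du$ under $\Psi\circ Y_e$.

When $u_i$ alone varies, $x_i$ describes a curve of slope at most $\kappa<1$. Such a curve crosses each wall once, and $u_i$ spends a length at most $C\delta$ in its $\delta$-neighborhood. Hence (H1) gives $\sum_e|\rho_e|_1=|\rho|_1$. The family $\Lp\G=(g_{\xi,e},\rho_{\xi,e})_{\xi,e}$ therefore satisfies $[\Lp\G]=\Lp[\G]$ and $|\Lp\G|=|\G|$. We will see in Section~\ref{inequalities} that the $\rho_e$ have bounded variation. By \eqref{eq:sup} we also have, for nonnegative densities,
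\begin{equation}
\label{eq:nearS}
[\G]\{x:\dist(x_i,\Si)<\delta\}\le C\delta Z(\G).
\end{equation}

\emph{Resampling.} Freezing the variable $u_q$ at a value $t\in I$ in $(g_i)_{i\ne q}$ and in $\rho$ gives an admissible leaf and a density over $\Lambda\setminus\{q\}$. If we add $t$ to the index $\xi$, we obtain a family which represents the marginal of $[\G]$ and whose $Z$ is no larger.

Now restore site $q$, with the leaf $g_q=0$ and the factor $\rho_*(u_q)$, where $\rho_*=\frac12\Id_I$. Call the result $R_q\G$, and define $R_A\G$ by iteration. Since $\rho_*$ has variation one,
\begin{equation}
\label{eq:R}
[R_A\G](\vf)=[\G](R_A\vf),\qquad|R_A\G|=|\G|,\qquad Z(R_A\G)\le Z(\G).
\end{equation}
This operation sends $(p,\eta)$-pairs to $(p,\eta)$-pairs, so that $\|R_A\vf\|_s\le\|\vf\|_s$.

\emph{Multiplication.} Multiplying $\rho_\xi$ by $f(u,g_\xi(u))$, where $f$ is an observable, gives a family $f\G$. By \eqref{eq:leaf} and the definition \eqref{eq:s},
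\begin{equation}
\label{eq:mult}
Z(f\G)\le C\|f\|Z(\G),\qquad\|f\vf\|_*\le C\|f\|\,\|\vf\|_* .
\end{equation}
For the second bound, evaluate $f$ on the first leaf for both members of a $(q,\eta)$-pair. This costs at most $\min\{\eta,2\}\operatorname{Lip}_q(f)|\vf|_\infty$, and then the first bound applies.

We call a signed measure \emph{$A$-null} if it vanishes on all bounded functions that do not depend on the sites in $A$. Such a measure satisfies $\nu(\vf)=\nu(\vf-R_A\vf)$. By locality, $\Lp^t\nu$ is then $A^{+t}$-null.

\begin{lemma}
\label{lem:telescope}
\begin{enumerate}
\item[(i)] $|[\G](\vf-R_A\vf)|\le|A|\,Z(\G)\|\vf\|_u$.
\item[(ii)] Suppose that $\G$ and $\bar\G$ have the same densities and that $d_i(g_\xi,\bar g_\xi)\le\eta e^{-|i-q|}$ for all $i,\xi$. Then $|[\G](\vf)-[\bar\G](\vf)|\le C\eta^\beta Z(\G)\|\vf\|_s$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), resample the sites of $A$ one at a time and use \eqref{eq:R}. For (ii), replace the components of $g_\xi$ by those of $\bar g_\xi$ one at a time. The intermediate leaves are admissible, since \eqref{eq:leaf} is a condition on each component separately. Finally, $\sum_ie^{-\beta|i-q|}\le C$.
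\end{proof}

\section{Lasota-Yorke Estimates}
\label{inequalities}

\subsection{Estimating the Variation}

We prove \eqref{eq:ly}, without using (H4). Put $\hat V_j(\rho)=\sum_ie^{-|i-j|/2}V_i(\rho)$ and note that $\sum_ke^{-|k-j|}\hat V_k\le C\hat V_j$. We claim that, for every $r\in(0,1]$,
\begin{equation}
\label{eq:onestep}
\sum_{e\in E^\Lambda}V_j(\rho_e)\le(\theta_0+Cr^\alpha)V_j(\rho)+C\zeta\hat V_j(\rho)+Cr^{-1}|\rho|_1 .
\end{equation}
Granting this, integrate over the family and take first $r$ and then $\ve$ small. We obtain $Z(\Lp\G)\le\theta Z(\G)+C|\G|$ with $\theta=\frac12(1+\theta_0)$, and \eqref{eq:ly} follows by iteration.

Since $V_j$ is lower semicontinuous in $L^1$, we may make two approximations. First, we assume that $\rho$ is smooth with compact support in $(-1,1)^\Lambda$. Second, for $e\in E$ we replace $w_e$ by $w_e^\delta=\psi_ek_e^\delta$, where
\[
k_e^\delta(u,s)=\min\Big\{1,\Big(\delta^{-1}\min\{u-\ell_e^-(s),\,\ell_e^+(s)-u\}-1\Big)_+\Big\}.
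\]
Our bounds will be uniform in $\delta$. For $e\in E^\Lambda$, the function $f_e=\rho\prod_iw^\delta_{e_i}(x_i)$ is Lipschitz with compact support in $\Omega_e$.

\medskip\noindent\emph{Step 1: cutting.} On a line in direction $j$, the superlevel sets of $k^\delta_{e_j}(x_j)$ are intervals. Multiplication by the indicator of an interval does not increase the variation of a compactly supported function on $\R$. Hence neither does multiplication by $k^\delta_{e_j}(x_j)$. With $f'=\rho\prod_{i\ne j}w^\delta_{e_i}(x_i)$, this gives
\begin{equation}
\label{eq:cutj}
V_j(f_e)\le\int\psi_{e_j}(x_j)|\pd_jf'|\,du+C|f'|_1 .
\end{equation}
Let $\operatorname{lip}$ denote the local Lipschitz constant. Since $\sum_{e\in E}w_e^\delta\le1$,
\[
\sum_{(e_i)_{i\ne j}}V_j(f')\le V_j(\rho)+\sum_{i\ne j}\sum_{e\in E}\int|\rho|\,|\pd_jg_i|\,(\operatorname{lip}w_e^\delta)(x_i)\,du .
\]
Here $|\pd_jg_i|\le\zeta e^{-|i-j|}$. The integral of $(\operatorname{lip}w_e^\delta)(x_i)$ over $u_i\in I$ is at most $C$, because the walls are crossed transversally. By \eqref{eq:sup}, the double sum is at most $C\zeta\hat V_j(\rho)$. We now sum \eqref{eq:cutj} over $e$, with and without the weight $\lambda_{e_j}$, and use (H3):
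\begin{equation}
\label{eq:cut}
\sum_e\lambda_{e_j}V_j(f_e)\le\theta_0V_j(\rho)+C\zeta\hat V_j(\rho)+C|\rho|_1,\qquad\sum_eV_j(f_e)\le C\hat V_j(\rho).
\end{equation}

\medskip\noindent\emph{Step 2: the singular Jacobian.} For $e\in E$ and $x=(u,s)\in D_e\cap B$, let $J_e(x)=|\pd_1a_e(u',s)|^{-1}$, with $u'$ as in (H2). A curve $s=c(u)$ with $|c'|\le\kappa$ meets $D_e$ in an interval. On this interval $u=a_e(u',c(u))$, so $u'$ is a monotone $\C^1$ function of $u$ with $|du'/du|\ge(1-\gamma)J_e$.

Since $T_e$ is H\"older, the integral of $\Id_{D_e}J_e$ over an interval of length $r$ is therefore at most $Cr^\alpha$. Divide each line in direction $i$ into such intervals, and on each of them bound $|\rho|$ by its variation plus its mean. We get
\begin{equation}
\label{eq:J}
\int|\rho|\,(\Id_{D_e}J_e)(x_i)\,du\le Cr^\alpha V_i(\rho)+Cr^{-1}|\rho|_1 .
\end{equation}

\medskip\noindent\emph{Step 3: expansion.} The image of $f_e$ under $Y_e$ is $\tilde\rho_e=(f_e\circ U)|\det DU|$ on $Y_e(\Omega_e)$, and zero elsewhere. Differentiating and changing variables back,
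\begin{equation}
\label{eq:push}
V_j(\tilde\rho_e)\le\int\Big(\sum_k|(DU)_{kj}|\,|\pd_kf_e|+|f_e|\,\big|\pd_j\log|\det DU|\big|\Big)du,
\end{equation}
where the factors involving $U$ are evaluated at $Y_e(u)$. By \eqref{eq:diag},
\[
|(DU)_{kj}|\le\lambda_{e_j}\delta_{kj}+C\zeta e^{-|k-j|}.
\]
By \eqref{eq:DU}, $\log|\det DU|=\sum_i\log|(a_1)_{ii}|-\log\det(1-a_2G)$. The derivative of the last term in direction $j$ is the trace of $(1-a_2G)^{-1}\pd_j(a_2G)$. This is bounded by $C\|\pd(a_2G)\|\sum_ie^{-|i-j|}\le C$. Moreover,
\[
|\pd_j(a_1)_{ii}|\le C\delta_{ij}+C|(G\,DU)_{ij}|\le C\delta_{ij}+C\zeta e^{-|i-j|}.
\]
Therefore
\[
\big|\pd_j\log|\det DU|\big|\le C+CJ_{e_j}(x_j)+C\zeta\sum_ie^{-|i-j|}J_{e_i}(x_i).
\]
Insert these bounds in \eqref{eq:push} and sum over $e$. Use \eqref{eq:cut} for the first term and \eqref{eq:J} for the second, taking $r=1$ in the terms that carry a factor $\zeta$. This proves \eqref{eq:onestep} with $\tilde\rho_e$ in place of $\rho_e$.

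\medskip\noindent\emph{Step 4: coupling.} The density $\rho_e$ is the image of $\tilde\rho_e$ under $\Psi$, where $D\Psi=1+\Or(\ve)$ and $\|\pd D\Psi\|\le C\ve$. The computation \eqref{eq:push}, with $\Psi^{-1}$ in place of $U$, gives
\[
V_j(\rho_e)\le V_j(\tilde\rho_e)+C\ve\sum_ke^{-|k-j|}V_k(\tilde\rho_e)+C\ve|\tilde\rho_e|_1 .
\]
By Step 3, $\sum_eV_k(\tilde\rho_e)\le C\hat V_k(\rho)$. This completes the proof of \eqref{eq:onestep}.

\subsection{Comparing Nearby Leaves}

Measures on distinct leaves are in general mutually singular. However, their densities are functions of the same variable $u$, and these we can compare.

\begin{lemma}
\label{lem:compare}
Let $\G$ and $\bar\G$ have the same densities. Suppose that their leaves, and the couplings used to evolve them, satisfy \eqref{eq:close}. Then
\[
\sum_{|\omega|=n}\int|\rho_{\xi,\omega}-\bar\rho_{\xi,\omega}|_1\,d\xi\le C\big(\eta^{2\beta}+n\eta'^{\,2\beta}\big)Z(\G).
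\]
\end{lemma}

\begin{proof}
First let $n=1$. We may assume $0<\eta+\eta'\le1$. Put $\eta_i=(\eta+\eta')e^{-|i-q|}$ and $\delta_i=\eta_i^{\alpha/2}$, so that $\sum_i\delta_i\le C(\eta+\eta')^{2\beta}$. Let $k$ be the uniform probability density on $\prod_i[-\delta_i,\delta_i]$. Then
\[
|k*\rho-\rho|_1\le\sum_i\delta_iV_i(\rho),\qquad|k(\cdot-v)-k(\cdot-\bar v)|_1\le\sum_i\delta_i^{-1}|v_i-\bar v_i| .
\]
By the first bound and \eqref{eq:ly}, we may replace all the $\rho_e$ and $\bar\rho_e$ by their convolutions with $k$, at a total cost of $C\sum_i\delta_i\,Z(\G)$.

Write $x=(u,g(u))$ and $\bar x=(u,\bar g(u))$. If $w_e(x)$ and $w_e(\bar x)$ are both positive, then the $i$th components of the images of $x$ and $\bar x$ differ by at most $C\eta_i^\alpha=C\delta_i^2$. The second bound therefore gives
\[
\sum_e|k*\rho_e-k*\bar\rho_e|_1\le C|\rho|_1\sum_i\delta_i+\int|\rho|\sum_e|w_e(x)-w_e(\bar x)|\,du .
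\]
For almost every $u$, the last sum is the $\ell^1$ distance between two product probability vectors. Hence it is at most $\sum_i\sum_{e\in E}|w_e(x_i)-w_e(\bar x_i)|$. The integral of the $i$th term over $u_i\in I$ is at most $C\eta_i$. By \eqref{eq:sup}, the last integral is thus bounded by $C\sum_i\eta_iV_i(\rho)$. This proves the case $n=1$.

In general, recall that the evolution of densities on a given leaf is linear and preserves the total $L^1$ norm. So from time $t$ to time $t+1$ the left side increases by at most the one-step error for the densities $\bar\rho_{\xi,\omega}$, $|\omega|=t$, placed on the leaves $g_{\xi,\omega}$ and $\bar g_{\xi,\omega}$. By Lemma~\ref{lem:contraction} and \eqref{eq:ly}, this error is at most $C(\gamma_1^t\eta+\eta')^{2\beta}Z(\G)$. Summing over $t<n$ concludes the proof.
\end{proof}

\subsection{A Single Site}

We now take a lattice with one site and no coupling. Its admissible leaves, which we denote by $c$, do not depend on $\ve$. For $k\le N$ and $l\in E^k$, let $c^l$ be the image of the leaf $0$ under the word $l$. Starting from $(c,\rho)$, let $L^N_{c,l}\rho$ be the sum of the densities $\rho_\omega$ over all words $\omega\in E^N$ that end with $l$.

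\begin{lemma}
\label{lem:site}
For every $\eta>0$ there are $k\le N$ with the following properties. For all $c$ and $\rho$, we have $d(c_\omega,c^l)\le\eta$ whenever $\omega\in E^N$ ends with $l\in E^k$, and
\begin{equation}
\label{eq:site}
\sum_{l\in E^k}\Big|L^N_{c,l}\rho-\Big(\int\rho\Big)L^N_{0,l}\rho_*\Big|_1\le\eta V(\rho).
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:contraction}, the first property holds for $k$ large. Fix such a $k$.

Let $\rho$ be a probability density and let $\nu_n$ be the measure obtained from $(c,\rho)$ after $n$ steps. By (H4), $\nu_n\to\mu_0$. By \eqref{eq:ly} and \eqref{eq:nearS}, the $\nu_n$ give uniformly small mass to small neighborhoods of $\Si$. The operation $\nu\mapsto(T_e)_*(w_e\nu)$ preserves weak convergence of sequences with this property, and it sends a measure bounded by $\nu_n$ to one bounded by $\nu_{n+1}$.

Applying $k$ such operations to $\nu_{N-k}$, we see that $L^N_{c,l}\rho$ converges weakly, as $N\to\infty$, to a limit that does not depend on $(c,\rho)$. The variations are bounded by \eqref{eq:ly}, so the convergence holds in $L^1$. By linearity, the left side of \eqref{eq:site} tends to zero for every $(c,\rho)$.

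The set of pairs $(c,\rho)$ with $V(\rho)\le1$ is totally bounded for $d(c,\bar c)+|\rho-\bar\rho|_1$. On this set the left sides of \eqref{eq:site}, for $N\ge k$, are uniformly equicontinuous by Lemma~\ref{lem:compare} with $\eta'=0$. Hence the convergence is uniform.
\end{proof}

\section{Decay of the Seminorms}
\label{decay}

In this section we prove \eqref{eq:main}. Let $\|\vf\|_*\le1$ and $\vf_n=P^n\vf$. Fix $\sigma\in[\theta^{1/4},1)$, to be chosen below, and an integer $n_0$. Set
\[
M=1+\max_{n\le n_0}\sigma^{-n}\|\vf_n\|_u .
\]
This is finite because $\|\vf_n\|_u\le2$. Our goal is to bound $M$ independently of $n_0$. The constants in this section depend neither on $n_0$ nor on $\sigma$.

\subsection{Families of Small Mass}

A family may have small mass and yet a variation of order one. We let it evolve until its variation is small too. This takes a logarithmic time, during which a local perturbation reaches few sites.

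\begin{lemma}
\label{lem:wait}
If $A=\{q\}^{+r}$ and $n\le n_0$, then
\[
\big|[\G](\vf_n-R_A\vf_n)\big|\le C(1+r)^d\,|\G|^{1/2}Z(\G)^{1/2}M\sigma^n .
\]
\end{lemma}

\begin{proof}
By homogeneity, assume that $Z(\G)=1$ and $|\G|=\delta\in(0,1]$. Let $\tau=\lceil\log\delta/\log\theta\rceil$, so that $\theta^\tau\le\delta$ and $\sigma^{-\tau}\le C\delta^{-1/4}$. We must estimate $\nu(\vf_n)$, where $\nu=[\G]-[R_A\G]$. If $n<\tau$, then $|\nu(\vf_n)|\le2\delta\le C\delta^{3/4}\sigma^n$.

Let $n\ge\tau$. The measure $\nu$ is $A$-null, so $\Lp^\tau\nu$ is $A^{+\tau}$-null. By \eqref{eq:R} and \eqref{eq:ly}, $\Lp^\tau\nu$ is represented by a family with $Z\le C\delta$. Lemma~\ref{lem:telescope}(i) gives
\[
|\nu(\vf_n)|=|\Lp^\tau\nu(\vf_{n-\tau})|\le C(1+r+\tau)^d\,\delta\,M\sigma^{n-\tau}\le C(1+r)^d\delta^{1/2}M\sigma^n .\qedhere
\]
\end{proof}

\subsection{Estimating the Stable Seminorm}

\begin{lemma}
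\label{lem:local}
Let $P'$ and $P''$ be the operators associated with two couplings. Suppose that the components of these couplings coincide for $|i-q|>1$, and differ by at most $\eta'$ otherwise. Let $(\G',\G'')$ be a $(q,\eta)$-pair with $Z(\G')\le1$. Then, for $t\ge1$ and $n\le n_0$,
\[
\big|[\G'](P'^{\,t}\vf_n)-[\G''](P''^{\,t}\vf_n)\big|\le C_t(\eta+\eta')^\beta M\sigma^n+C(\gamma_1^t\eta+\eta')^\beta\|\vf_n\|_s .
\]
\end{lemma}

\begin{proof}
Let $(g',\rho')$ and $(g'',\rho'')$ denote the two families after $t$ steps. Both are indexed by $(\xi,\omega)$. By locality, the difference $\nu=[g',\rho']-[g'',\rho'']$ is $A$-null for $A=\{q\}^{+(t+1)}$. Thus the quantity to be estimated is $\nu(\vf_n)=\nu(\vf_n-R_A\vf_n)$. We split
\[
\nu=[g',\rho'-\rho'']+\big([g',\rho'']-[g'',\rho'']\big).
\]
The two terms need not be $A$-null, which is why we inserted $R_A$ before splitting.

The first term has $Z\le C$ by \eqref{eq:ly}, and mass at most $C_t(\eta+\eta')^{2\beta}$ by Lemma~\ref{lem:compare}. We estimate it by Lemma~\ref{lem:wait}. For the second term we use Lemmas~\ref{lem:contraction} and \ref{lem:telescope}(ii), together with \eqref{eq:ly} and the bound $\|\vf_n-R_A\vf_n\|_s\le2\|\vf_n\|_s$.
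\end{proof}

Taking $P'=P''=P$ and $\eta'=0$, we obtain
\begin{equation}
\label{eq:srec}
\|\vf_{n+t}\|_s\le C_tM\sigma^n+C\gamma_1^{\beta t}\|\vf_n\|_s .
\end{equation}
Fix $t_0$ such that the last coefficient is at most $\frac14$ for $t=t_0$, and require $\sigma^{t_0}\ge\frac12$. With $n=0$, \eqref{eq:srec} gives $\|\vf_t\|_s\le CM$ for $t\le t_0$. With $t=t_0$, it gives
\[
\sigma^{-n-t_0}\|\vf_{n+t_0}\|_s\le CM+\tfrac12\sigma^{-n}\|\vf_n\|_s .
\]
By induction,
\begin{equation}
\label{eq:sbound}
\|\vf_n\|_s\le CM\sigma^n\qquad(n\le n_0).
\end{equation}
We insert this in Lemma~\ref{lem:local}, now with $\eta=0$. For $P',P''$ as in that lemma, we get
\begin{equation}
\label{eq:change}
\big|[\G](P'^{\,t}\vf_n-P''^{\,t}\vf_n)\big|\le C_t\,\eta'^{\,\beta}Z(\G)M\sigma^n\qquad(n\le n_0).
\end{equation}

\subsection{Estimating the Unstable Seminorm}

Let $\eta\in(0,1)$ and take $k,N$ from Lemma~\ref{lem:site}. We claim that
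\begin{equation}
\label{eq:urec}
\|\vf_{n+N}\|_u\le\big(C\eta^\beta+C_N\zeta^\beta\big)M\sigma^n\qquad(n+N\le n_0).
\end{equation}
Fix $q$ and a family with $Z(\G)\le1$. We estimate $[\G](\vf_{n+N}-R_q\vf_{n+N})$ in three steps, omitting the index $\xi$.

\medskip\noindent\emph{Step 1: decoupling the leaves.} Define $c(u_q)$ by setting $u_i=0$, $i\ne q$, in $g_q$. Define $g'(u_{\ne q})$ by setting $u_q=0$ in $(g_i)_{i\ne q}$. The product leaf $c\times g'$ is admissible, and $d_i(g,c\times g')\le2\zeta e^{-|i-q|}$ by \eqref{eq:leaf}.

By Lemma~\ref{lem:telescope}(ii) and \eqref{eq:sbound}, we may replace $g$ by $c\times g'$ at a cost of $C\zeta^\beta M\sigma^n$. We are left with $([\G_1]-[\G_2])(P^N\vf_n)$, where
\[
\G_1=(c\times g',\,\rho),\qquad\G_2=\Big(0\times g',\ \rho_*(u_q)\int\rho\,du_q\Big).
\]
Both families have $Z\le1$.

\medskip\noindent\emph{Step 2: decoupling the dynamics.} Let $\bar h_q=0$, and for $i\ne q$ obtain $\bar h_i$ from $h_i$ by setting $x_q=0$. The corresponding operator is a product $\bar P=Q\otimes P_{\ne q}$, where $P_{\ne q}$ acts on the sites other than $q$. By \eqref{eq:change}, we may replace $P^N$ by $\bar P^N$ at a cost of $C_N\ve^\beta M\sigma^n$.

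\medskip\noindent\emph{Step 3: mixing at site $q$.} After $N$ steps of the decoupled dynamics, both families have $Z\le C$. Their leaves are $c_\omega\times g'_{\omega'}$ and $0_\omega\times g'_{\omega'}$, where $\omega$ is the word at $q$ and $\omega'$ is the word at the other sites.

Replace both $c_\omega$ and $0_\omega$ by $c^l$, where $l$ consists of the last $k$ letters of $\omega$. Each family and its replacement form a $(q,\eta)$-pair. By \eqref{eq:sbound}, the cost is therefore at most $C\eta^\beta M\sigma^n$.

The two families now have the same leaves $c^l\times g'_{\omega'}$, so we can subtract their densities. Let $L'_{\omega'}$ denote the evolution of densities on $g'$ along $\omega'$. The difference is a family $\mathcal H$, indexed by $(\xi,l,\omega')$, with densities
\[
L'_{\omega'}\Big(L^N_{c,l}\rho-L^N_{0,l}\rho_*\int\rho\,du_q\Big).
\]
Here $L^N_{c,l}$ acts on the variable $u_q$, and $L'_{\omega'}$ acts on the other variables.

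We have $Z(\mathcal H)\le C$ by the triangle inequality. Applying \eqref{eq:site} on each line in direction $q$, we get $|\mathcal H|\le\eta Z(\G)\le\eta$. Finally, $[\mathcal H]$ is $\{q\}$-null. Indeed, $g'_{\omega'}$ depends neither on $u_q$ nor on $l$, and the above densities give zero when integrated over $u_q$ and summed over $l$. Lemma~\ref{lem:wait} now yields $|[\mathcal H](\vf_n)|\le C\eta^{1/2}M\sigma^n$. This proves \eqref{eq:urec}.

\begin{proof}[Proof of \eqref{eq:main}]
Choose $\eta$ so that $C\eta^\beta\le\frac18$ in \eqref{eq:urec}. This determines $N$. Next, choose $\sigma\in[\theta^{1/4},1)$ such that $\sigma^{t_0}\ge\frac12$ and $\sigma^N\ge\frac12$. Finally, take $\ve$ so small that $C_N\zeta^\beta\le\frac18$.

Then $\sigma^{-n}\|\vf_n\|_u$ is at most $4$ for $n<N$, and at most $M/2$ for $N\le n\le n_0$. Hence $M\le5$. Since $n_0$ is arbitrary, this and \eqref{eq:sbound} prove \eqref{eq:main}. We note that \eqref{eq:change} now holds for all $n$, with $M=5$.
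\end{proof}

\section{Statistical Properties and Perturbation Results}
\label{statistics}

From now on $\Lambda$ is arbitrary. We will increase $\sigma<1$ finitely many times, without changing notation.

\subsection{Reduction to Finite Families}

Let $\nu$ be $K$-regular. We will estimate expressions of the form
\begin{equation}
\label{eq:moment}
\nu\big(P^{m_1}(f_1P^{m_2}(f_2\cdots P^{m_k}f_k))\big),
\end{equation}
where the $f_j$ are observables. By locality, such an expression is unchanged if we restrict to a large finite set of sites and freeze the remaining variables in $\Phi$ at $0$. The corresponding marginal of $\nu$ is a weak limit of probability measures $[\G]$ with $Z(\G)\le K$.

If $\vf$ is continuous, then $P\vf$ is continuous at all points with no coordinate in $\Si$. By \eqref{eq:ly} and \eqref{eq:nearS}, all the measures $\Lp^n[\G]$ give uniformly small mass to a small neighborhood of the remaining points. Hence weak convergence is preserved by each application of $\Lp$ and by each multiplication by $f_j$. So \eqref{eq:moment} is the limit of the same expressions with $[\G]$ in place of $\nu$, and the estimates of the previous sections apply to it.

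The same argument, together with the description of marginals in Section~\ref{families}, shows two more facts. The measure $\Lp^n\nu$ is $(\theta^nK+C)$-regular, and $\Lp$ is weakly continuous on the set of $K$-regular measures. This set is weakly closed by definition.

\subsection{Proof of Theorem~\ref{thm:srb}}

Suppose that $[\G](1)=0$ and that $\vf$ depends only on the sites in $A$. Then $R_{A^{+n}}P^n\vf$ is constant. Since $|A^{+n}|\le C(1+n)^d|A|$, Lemma~\ref{lem:telescope}(i) and \eqref{eq:main} give, after increasing $\sigma$,
\begin{equation}
\label{eq:memory}
|[\G](P^n\vf)|\le C|A|\,Z(\G)\|\vf\|_*\,\sigma^n .
\end{equation}

Apply this to $\nu-\Lp^k\nu$, with $\nu$ regular. We find that $\Lp^n\nu(f)$ is a Cauchy sequence for every observable $f$. Thus $\Lp^n\nu$ converges weakly to a measure $\mu$, which is $C$-regular and invariant. Applying \eqref{eq:memory} to the difference between an arbitrary regular measure and $\mu$ proves (1). It also proves that $\mu$ is the only SRB measure.

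Next, let $X^0$ have a $K$-regular law $\nu$. Take times $n_1\le\dots\le n_k$, observables $f_j$ that depend on the sites in $A$, and $1\le l<k$. Then
\[
\mathbb E\prod_{j\le k}f_j(X^{n_j})=\nu'(P^{n_{l+1}-n_l}\vf),
\]
where
\[
\nu'=f_l\Lp^{n_l-n_{l-1}}\cdots f_1\Lp^{n_1}\nu,\qquad\vf=f_{l+1}P^{n_{l+2}-n_{l+1}}(\cdots P^{n_k-n_{k-1}}f_k).
\]
Proposition~\ref{prop:main} and \eqref{eq:mult} bound $Z$ for $\nu'$, and $\|\vf\|_*$, uniformly in the times. Applying \eqref{eq:memory} to $\nu'-\nu'(1)\Lp^{n_l}\nu$, we obtain
\begin{equation}
\label{eq:multiple}
\begin{split}
\Big|\operatorname{Cov}\Big(\prod_{j\le l}f_j(X^{n_j}),&\prod_{j>l}f_j(X^{n_j})\Big)\Big|\\
&\le C_kK|A|(1+n_k-n_{l+1})^d\,\sigma^{n_{l+1}-n_l}\prod_j\|f_j\| .
\end{split}
\end{equation}

To prove (2), let $D=\dist(A_f,A_{f'})$. If $n\ge D/4$, the claim follows from \eqref{eq:multiple} with $k=2$ and $\nu=\mu$, after increasing $\sigma$. If $n<D/4$, let $\nu$ be Lebesgue measure and $t=\lfloor D/4\rfloor$. Since $2t+n<D$, the variables $f(X^t)$ and $f'(X^{t+n})$ are independent. In other words,
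\[
\Lp^t\nu(f\,P^nf')=\Lp^t\nu(f)\,\Lp^{t+n}\nu(f').
\]
By \eqref{eq:memory}, \eqref{eq:mult} and \eqref{eq:main}, we may replace the three measures by $\mu$ with an error of at most $C(1+n)^d|A_f\cup A_{f'}|\,\|f\|\,\|f'\|\,\sigma^t$. Increasing $\sigma$ again gives (2).

For (3) we use the method of cumulants (compare \cite{BjG}). The joint cumulant of $f(X^{n_1}),\dots,f(X^{n_k})$ is a polynomial in the mixed moments. It vanishes if these moments factor across a splitting of the variables into two nonempty groups. Split at the largest gap between consecutive times and use \eqref{eq:multiple}. This shows that the cumulant is at most $C_{k,K,f}(1+n_k-n_1)^d\sigma^{(n_k-n_1)/k}$ in absolute value. Hence each cumulant of $S_n$ of order $k\ge2$ is $\Or(n)$.

In particular, the fourth central moment of $S_n$ is $\Or(n^2)$. Also $\mathbb ES_n=n\mu(f)+\Or(1)$ by (1). The strong law follows from the Borel-Cantelli lemma.

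By \eqref{eq:memory}, $\operatorname{Cov}(f(X^t),f(X^{t+j}))$ converges as $t\to\infty$ to $c_j=\mu(fP^jf)-\mu(f)^2$. By \eqref{eq:multiple} it is $\Or(\sigma^j)$, uniformly in $t$. So the variance of $S_n/\sqrt n$ tends to $c_0+2\sum_{j\ge1}c_j$, while its higher cumulants tend to zero. This proves the Central Limit Theorem.\qed

\subsection{Proof of Theorem~\ref{thm:stability}}

The measure $\bar\mu$ is $C$-regular and invariant for $\bar P$. By Theorem~\ref{thm:srb}(1),
\[
\bar\mu(f)-\mu(f)=\sum_{n\ge0}\bar\mu\big((\bar P-P)P^nf\big).
\]
Only the components $h_i$ with $\dist(i,A_f)\le n$ affect the $n$th term. Change them into $\bar h_i$ one at a time. By \eqref{eq:change} with $t=1$, each change costs at most $C|h_i-\bar h_i|_\infty^\beta\|f\|\sigma^n$. Summing over $n\ge\dist(i,A_f)$, and then over $i$, proves the theorem.\qed

\section{Billiards and Piecewise Hyperbolic Maps}
\label{applications}

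\subsection{Charts}
\label{charts}

A \emph{diamond} is an open rectangle with sides of slope $\pm1$. Diamonds are order convex. In both applications we construct the following objects.
\begin{itemize}
\item[(a)] A finite union $O\subset\frac14B$ of diamonds with disjoint closures, and a surjective $\C^2$ immersion $\Pi:\overline O\to\M$.
\item[(b)] Finitely many branches with $D_e\subset O$, $T_e(D_e)\subset O$ and $\Pi\circ T_e=T\circ\Pi$. They satisfy (H2) and (H3), and (H1) with $O$ in place of $B$. Moreover, for $x\in O\setminus\Si$ the measure $\sum_ew_e(x)\delta_{T_ex}$ depends only on $\Pi x$.
\end{itemize}

Two remarks simplify the construction. First, any finite collection of diamonds can be placed in $\frac14B$ by translations and a common scaling. This does not change the first derivatives of the $\chi_e$, so we ignore it below.

Second, for a branch with a small domain it suffices to define $\chi_e$ near one point. Indeed, we may precompose each variable with a smooth $1$-Lipschitz function that is the identity near that point, has small range and is locally constant outside a compact set. This produces a global map as in (H2).

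\begin{lemma}
\label{lem:complete}
Assume (a) and (b). Consider the absolutely continuous probability measures on $\C^2$ curves in $O$ of slope at most $\kappa$. Suppose that the images under $T^n\circ\Pi$ of all these measures converge weakly to the same limit $\mu_T$. Then we can add branches, with domains outside $O$, so as to obtain a local system satisfying (H1)--(H4).
\end{lemma}

\begin{proof}
Extend the sides of the diamonds to lines and add these lines to $\Si$. They cut a large diamond containing $B$ into finitely many smaller diamonds. Let $D^1,\dots,D^p$ be those that lie outside $O$. Choose a horizontal segment $x_*+[-r,r]\times\{0\}\subset O$ and a large integer $K$. Let $(\psi_j(u))_{|j|\le K}$ be a smooth partition of unity on $I$, subordinate to the intervals $\{|Ku-j|<1\}$.

For each $a$ and $j$, add the branch with domain $D^a\cap\{|Ku-j|<1\}$, weight $\psi_j$ and map $(u,s)\mapsto x_*+(r(Ku-j),0)$. Its cross map is affine, and we cut it off as above. It has $\lambda_e=(rK)^{-1}$. The new branches add at most $p/(rK)$ to the sum in (H3). Hence (H1)--(H3) hold for $K$ large, once their walls are added to $\Si$.

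Let $\nu$ be as in (H4). Then $\nu Q$ is a finite sum of absolutely continuous measures on $\C^2$ curves in $O$ of slope at most $\kappa$. Hence $\Pi_*(\nu Q^n)\to\mu_T$.

By approximation in $L^1$, we may assume that the density of $\nu$ has bounded variation. The estimate \eqref{eq:ly} was proved without (H4), and for one uncoupled site it holds with any sufficiently large $H$. So by \eqref{eq:nearS}, any limit $\nu'=\lim\nu Q^{n_j}$ gives no mass to $\Si$. It follows that $\nu'$ is carried by $O$ and that $\nu Q^{n_j+1}\to\nu'Q$. By (b), $\nu'Q$ depends only on $\Pi_*\nu'=\mu_T$. This proves (H4).
\end{proof}

We call a measure on $\M^\Lambda$ $K$-regular if it is the projection of a $K$-regular measure carried by $\overline O{}^\Lambda$. The measure $m$ lifts to a density of bounded variation, so $m^\Lambda$ is regular. An observable $f$ on $\M^\Lambda$ lifts to $\overline O{}^\Lambda$. By McShane's theorem, the lift extends to an observable on $B^\Lambda$ of norm at most $C\|f\|$.

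In both applications the sets $T_e(D_e)$ will stay at a positive distance from $\pd O\setminus\Pi^{-1}(\pd\M)$. A small coupling on $\M^\Lambda$ therefore lifts to a map near the identity which sends $(\bigcup_eT_e(D_e))^\Lambda$ into $O^\Lambda$. For billiards this uses the condition on $h_i$ at $\phi_i=\pm\frac\pi2$. Each component of the lift depends on boundedly many variables, so the lift extends to a coupling on $(\R^2)^\Lambda$ of size at most $C\ve$.

Start the resulting chain from a regular measure on $\overline O{}^\Lambda$. Almost surely, it never meets $\Si$ at any site and it stays in $O^\Lambda$. Consequently $\Pi X^n=F^n(\Pi X^0)$. The SRB measure of the chain is carried by $\overline O{}^\Lambda$, being the limit of the laws of $X^n$. Theorems~\ref{thm:srb} and \ref{thm:stability} thus project to the corresponding statements for $F$. It remains to verify the assumptions of Lemma~\ref{lem:complete}.

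\subsection{Proof of Theorem~\ref{thm:billiards}}

We use the coordinates
\[
u=\vartheta+\phi,\qquad s=\vartheta-\phi .
\]
They are the directions of the outgoing velocity and of the reversed incoming velocity. For each scatterer take the diamond $\{-\pi<\vartheta<3\pi,\ |\phi|<\frac\pi2\}$, and let $\Pi$ reduce $\vartheta$ modulo $2\pi$.

\medskip\noindent\emph{The cross form.} Let $\nv(t)=(\cos t,\sin t)$ and $\nv^\perp=\nv'$. The point $z(\vartheta)$ of a scatterer with outer normal $\nv(\vartheta)$ is a $\C^2$ function of $\vartheta$. It satisfies $z'=\varrho\,\nv^\perp$, where $\varrho$ is the radius of curvature.

Consider a flight of length $\tau$ from $(u,s)$ to a point $(u',s')$ of a second scatterer, parametrized by $\tilde z$. Then $s'-u$ is an odd multiple of $\pi$, and
\begin{equation}
\label{eq:flight}
\Big\langle\tilde z\Big(\frac{u'+s'}2\Big)-z\Big(\frac{u+s}2\Big),\ \nv^\perp(u)\Big\rangle=0 .
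\end{equation}
Put $p=\frac12\varrho\cos\phi$, and let $p'$ be the same quantity at the second collision. Since $ds'=du$, the differential of the left side of \eqref{eq:flight} is
\[
-(\tau+p+p')\,du-p'\,du'-p\,ds .
\]
The coefficient of $du$ does not vanish, even at tangential collisions. Hence \eqref{eq:flight} locally defines a $\C^2$ function $u=a(u',s)$, and $s'=b(u',s)$ differs from $a$ by a constant. We have
\begin{equation}
\label{eq:billiard}
\pd_1a=-\frac{p'}{\tau+p+p'},\qquad\pd_2a=-\frac{p}{\tau+p+p'} .
\end{equation}
Thus $|\pd_1a|+|\pd_2a|\le\gamma_0:=\varrho_{\max}/(\tau_{\min}+\varrho_{\max})<1$. Fix $\gamma_0<\gamma<\kappa<1$. Then
\begin{equation}
\label{eq:lambda}
\frac{|\pd_1a|}{1-\kappa|\pd_2a|}\le\frac{p'}{\tau+p'}\le\gamma_0 .
\end{equation}

\medskip\noindent\emph{The branches near a point.} Fix $x_0\in\M$ and follow its ray in the plane until it first enters the interior of a scatterer $\Gamma_k$. Let $\Gamma_1,\dots,\Gamma_{k-1}$ be the scatterers that it grazes on the way.

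For $l<k$, let $z_l(u)$ be the point of $\pd\Gamma_l$, near the grazing point, whose tangent is parallel to $\nv(u)$. Set $f_l(x)=\pm\langle z_l(u)-z(\vartheta),\nv^\perp(u)\rangle$. We choose the sign so that, for $x$ near $x_0$, the ray of $x$ meets the interior of $\Gamma_l$ exactly when $f_l(x)>0$. Then
\[
df_l=\mp\big((\tau_l+p)\,du+p\,ds\big),\qquad\tau_l=\langle z_l(u)-z(\vartheta),\nv(u)\rangle>0 .
\]
So if $W$ is a small diamond around $x_0$, then $f_l$ is strictly monotone for $\preceq$ on $W\cap\M$. In particular, its zero set lies in a wall.

Let $D_l$ be the set of points of $W\cap\operatorname{int}\M$ at which $f_j<0$ for all $j<l$ and, if $l<k$, $f_l>0$. These sets are open and order convex, and they cover $W\cap\M$ up to finitely many walls. We discard those that are empty.

On $D_l$ the next collision is with $\Gamma_l$ and is not tangential, so $\pd_1a\ne0$. Since $\Gamma_l$ has positive curvature, $T$ is $\frac12$-H\"older on $D_l$. Lift $T|_{D_l}$ to a continuous map $T_l$ with values in $O\cap\{-1<\vartheta<2\pi+1\}$. If $W$ is small enough, (H2) holds by \eqref{eq:billiard}. For $l<k$, the supremum of $p'$ on $D_l$ tends to zero as $W$ shrinks. By \eqref{eq:lambda} we may therefore assume that $\sum_{l\le k}\lambda_l\le\gamma$.

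\medskip\noindent\emph{The global system.} Cover $\M$ by finitely many such diamonds $W$. Choose smooth functions $\psi_W\ge0$, supported in $W$, whose sum is at most one everywhere and equals one on $\M$.

There is one branch for each $W$, each $l$ and each lift $\hat W$ of $W$ that meets $O$. Its domain is $\hat W\cap O\cap\Pi^{-1}D_l$, its weight is the lift of $\psi_W$ to $\hat W$, and its map is $T_l\circ\Pi$. These branches satisfy (b), with $\sum_e\lambda_e\psi_e\le\gamma$.

\medskip\noindent\emph{Equidistribution.} A curve of slope at most $\kappa$ in the coordinates $(u,s)$ is increasing in $(\vartheta,\phi)$. We use the following classical fact: if $\nu$ is an absolutely continuous probability measure on an increasing $\C^2$ curve, then $T^n_*\nu\to m$ weakly.

For proper standard families this is \cite[Theorem 7.31]{CM}. The general case reduces to that one by approximating the density in $L^1$, because iteration gives bounded curvature and makes a standard pair proper \cite[Chapters 4 and 7]{CM}. Thus Lemma~\ref{lem:complete} applies, with $\mu_T=m$.\qed

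\subsection{Proof of Theorem~\ref{thm:maps}}

By strict invariance of the cones and compactness, there are $\gamma'<1$ and finitely many diamond-shaped charts $\Pi_j:O_j\to\M$, covering $\M$, with the following properties. The vertical direction lies in $C^s$ and, for every branch of $T$ arriving in the chart,
\[
DT(C^u)\subset\{|ds|\le\gamma'|du|\},\qquad\{|ds|\le|du|/\gamma'\}\subset C^u .
\]
Let $\lambda>1$ be a lower bound for the expansion in the two cones. Read in these charts, each branch of $T^k$ has locally a $\C^2$ cross form. Following horizontal vectors forward and vertical vectors backward, we find
\[
0<|\pd_1a|\le C\lambda^{-k},\qquad|\pd_2b|\le C\lambda^{-k},\qquad|\pd_2a|\le\gamma',\qquad|\pd_1b|\le\gamma' .
\]
Fix $\gamma'<\gamma<\kappa<1$. For large $k$, (H2) holds on small domains with $\alpha=1$, and $\lambda_e\le C\lambda^{-k}$.

Let $W$ be a small diamond around a point of $\overline O$. The singularities of $T^k$ in $W$ lie on at most $CK(k)$ preimages of the arcs. By (P1) and the invariance of $C^u$, each of these is contained in a wall. Sort the functions defining these walls pointwise in increasing order. This divides $W\cap O$, up to walls, into at most $CK(k)$ order convex sets.

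In each of these sets the itinerary of length $k$ is locally constant, hence constant along increasing paths. So the points with a given itinerary again form an order convex set. In total, we obtain at most $CK(k)^2$ cells in $W$.

Choose a partition of unity $(\psi_W)$ on $\overline O$ as before, and a smooth partition of unity $(\varsigma_j)$ on $\M$ subordinate to the charts. To each cell and each $j$, associate the branch $\Pi_j^{-1}\circ T^k\circ\Pi$ with weight $\psi_W\cdot\varsigma_j\circ T^k\circ\Pi$. Here $T^k$ denotes the smooth extension from the cell, and we omit the branch if its weight vanishes identically. If the $W$ are small, the remaining branches are well defined and their images are relatively compact in $O$.

The resulting kernel is $\sum_j\varsigma_j(y)\delta_{\Pi_j^{-1}y}$ with $y=T^k\Pi x$, which depends only on $\Pi x$. Moreover, $\sum_e\lambda_e\psi_e\le CK(k)^2\lambda^{-k}$, which is less than one for large $k$ by (P2). Hence (a) and (b) hold for $T^k$. The last assumption of Lemma~\ref{lem:complete} is (P3).\qed

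\end{document}
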